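\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\surp}{sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ot}{\otimes}

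\title{Tight bounds for MaxCut in hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $r$-surplus of a hypergraph is the amount by which its largest $r$-cut exceeds the expected size of a random $r$-cut. Conlon, Fox, Kwan and Sudakov conjectured that if $k\geq 4$ or $r\geq 3$, then every $k$-uniform hypergraph with $m$ edges has $r$-surplus $\Omega(m^{2/3})$. Janzer and Portier recently proved the bound $\Omega(m^{2/3-\eps})$ for $k$ sufficiently large in terms of $\eps$. We settle the conjecture in every case. It is true unless $r=3$ and $k\in\{3,4\}$. In these two cases it is false, and we show that the smallest possible surplus is $\Theta(m^{2/3}(\log\log m/\log m)^{1/3})$.
\end{abstract}

\maketitle

\section{Introduction}

Every graph with $m$ edges has a cut with at least $m/2$ edges, since this is the average over all cuts. How much one can gain over the average is a classical extremal question. Edwards \cite{Ed} showed that a gain of order $\sqrt m$ is always possible, and complete graphs allow no more. See \cite{JTY} for recent progress on graphs which are far from extremal.

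In this paper we answer the same question for hypergraphs. An \emph{$r$-cut} of a $k$-uniform hypergraph (or \emph{$k$-graph}) $H$ is a colouring of its vertices with $r$ colours, and its \emph{size} is the number of edges on which all $r$ colours appear. Such cuts were first studied by Erd\H os and Kleitman \cite{EK}. The \emph{surplus} of an $r$-cut is its size minus the expected size of a uniformly random $r$-cut, and the \emph{$r$-surplus} $\surp_r(H)$ is the largest surplus of an $r$-cut of $H$.

For $(r,k)=(2,3)$, the smallest surplus of a hypergraph with $m$ edges is again of order $\sqrt m$. In all the remaining cases, Conlon, Fox, Kwan and Sudakov \cite{CFKS} proved the lower bound $\Omega(m^{5/9})$. They also gave the following upper bound.

\begin{theorem}[Conlon--Fox--Kwan--Sudakov {\cite[Theorem 1.3]{CFKS}}]\label{thm:random}
Fix $k\ge4$ and $2\le r\le k$. With high probability, the binomial random $k$-graph $G_k(n,n^{3-k})$, which has $m=\Theta(n^3)$ edges, has $r$-surplus $O(m^{2/3})$.
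\end{theorem}

For $k=3$ the complete $3$-graph gives the same bound. They conjectured that these examples are optimal.

\begin{conjecture}[Conlon--Fox--Kwan--Sudakov \cite{CFKS}]\label{conj}
If $2\le r\le k$ and $(r,k)\notin\{(2,2),(2,3)\}$, then $\surp_r(H)=\Omega(m^{2/3})$ for every $k$-graph $H$ with $m$ edges.
\end{conjecture}

R\"aty and Tomon \cite{RT} used graph energy to obtain the bound $m^{3/5-o(1)}$ when $r\geq3$ and $r\in\{k-1,k\}$. The closest result to the conjecture so far is due to Janzer and Portier.

\begin{theorem}[Janzer--Portier \cite{JP}]
Let $\eps>0$, let $k$ be sufficiently large in terms of $\eps$, and let $2\le r\le k$. Then $\surp_r(H)=\Omega(m^{2/3-\eps})$ for every $k$-graph $H$ with $m$ edges.
\end{theorem}

Our first result removes both the $\eps$ and the assumption that $k$ is large. It proves Conjecture~\ref{conj} for all but two pairs $(r,k)$, and in particular for $2$-cuts of $k$-graphs for every $k\ge4$.

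\begin{theorem}\label{thm:main}
Let $2\le r\le k$, and suppose that $r\ge4$ or $k\ge r+2$. Then $\surp_r(H)=\Omega(m^{2/3})$ for every $k$-graph $H$ with $m$ edges.
\end{theorem}

The two remaining pairs are $(3,3)$ and $(3,4)$, and for them the conjecture fails.

\begin{theorem}\label{thm:upper}
Let $k\in\{3,4\}$. For every large $m$, there is a $k$-graph $H$ with $m$ edges such that
\[
\surp_3(H)=O\Big(m^{2/3}\Big(\frac{\log\log m}{\log m}\Big)^{1/3}\Big).
\]
\end{theorem}

Finally, we show that this construction is best possible.

\begin{theorem}\label{thm:cubic}
Let $k\in\{3,4\}$ and let $m$ be large. Every $k$-graph $H$ with $m$ edges satisfies
\[
\surp_3(H)=\Omega\Big(m^{2/3}\Big(\frac{\log\log m}{\log m}\Big)^{1/3}\Big).
\]
\end{theorem}

Together with Theorem \ref{thm:random}, these results determine the smallest $r$-surplus up to a constant factor in every case covered by Conjecture \ref{conj}. Both lower bounds also hold for multihypergraphs, while the construction has no repeated edges.

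\section{Proof ideas}

\subsection{The basic setting}
Write $S=\surp_r(H)$. By biasing the random colour of each vertex, we obtain a multilinear polynomial $f$ which is at most $S$ on the cube $[-1,1]^V$. Its degree is at least $4$ in the setting of Theorem \ref{thm:main}, and exactly $3$ in the two exceptional cases. Its quadratic part is a negative multiple of $x^TAx$, where $A$ is the codegree matrix. We aim to gain from its top-degree part, which is given by a tensor $T$.

Several ingredients come from earlier work. Bounding the energy (that is, the trace norm) of $A$ in terms of the surplus is an idea of R\"aty and Tomon \cite{RT}. Our rounding inequality, Lemma~\ref{lem:second}, is a variant of the SDP bound for hypergraphs of Janzer and Portier \cite{JP}, whose modular vectors also serve to isolate terms of top degree. The removal of vertices of large degree or codegree follows \cite{CFKS}. We also use Krivine's rounding method \cite{Kr}, and the truncation argument with which Haagerup and Musat \cite{HM} proved the noncommutative Khintchine inequality of Lust-Piquard and Pisier \cite{LP}. We give full proofs of the versions that we need.

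\subsection{First main idea: correlated colourings}
Flatten $T$ into a matrix whose rows are indexed by the vertices, and let $\beta$ be its Gram matrix, scaled to have diagonal at most $1$. Colouring most vertices independently works well if $\beta$ has bounded eigenvalues. Eigenvalues of size $t\gg1$ arise, for example, if the vertices come in classes of $t$ twins. However, the projection $Q$ onto the eigenvectors with eigenvalue at least $t$ has diagonal at most $1/t$, so we can use biases with covariance about $tQ$. This multiplies our losses by $t$. If $f$ has degree at least $4$, it multiplies our gain by at least $t^{3/2}$, and the resulting estimates can be summed over all dyadic $t$.

\subsection{Second main idea: competing scales}
If $f$ is cubic, then the gain is also multiplied only by $t$, and all scales matter equally. Our construction exploits this by spreading $T$ over many scales, in such a way that any one cut can profit from only a few of them. The scales have to be separated by a power of $\log m$, so there is room for about $\log m/\log\log m$ of them. For the matching lower bound, we show that about $\log\log m$ consecutive dyadic scales can be treated at the price of one.

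\subsection{Organization of this paper}
Section \ref{sec:prelim} contains estimates for Gaussian vectors and matrices. In Section \ref{sec:poly} we introduce the polynomial $f$ and prove the bounds common to all cases. Theorems \ref{thm:main}, \ref{thm:cubic} and \ref{thm:upper} are proved in Sections \ref{sec:high}, \ref{sec:cubic} and \ref{sec:upper}, respectively. Section \ref{sec:upper} can be read independently.

\section{Preliminaries}\label{sec:prelim}

\textbf{Notation.} We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ depending only on $k$. Logarithms are in base $2$. For a matrix $M$, we write $M_v$ for its row $v$, $\|M\|$ for its operator norm, and $\|M\|_p$ for the $\ell_p$ norm of its singular values. For vectors and tensors, $\|\cdot\|_2$ is the Euclidean norm. Inner products are taken entrywise, $\circ$ is the entrywise product, and $\preceq$ is the positive semidefinite order. By the Schur product theorem,
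\begin{equation}\label{eq:schur}
0\preceq \Gamma\circ\Gamma'\preceq\|\Gamma\|\diag(\Gamma'_{vv})\qquad\text{for all }\Gamma,\Gamma'\succeq0.
\end{equation}

A \emph{flattening} of a tensor $X$ is a matrix obtained by dividing its indices into row indices and column indices. Let $X_{(j)}$ be the flattening whose only row index is the $j$th one, and let $G_j(X)=X_{(j)}X_{(j)}^T$. Applying a matrix $R_i$ to the $i$th index for each $i$, we have
\begin{equation}\label{eq:gram}
G_j\big((R_1\ot\dots\ot R_d)X\big)\preceq\Big(\prod_{i\ne j}\|R_i\|^2\Big)R_jG_j(X)R_j^T.
\end{equation}
We write $X(x^1,\dots,x^j)$ for the contraction of the first $j$ indices of $X$ with the vectors $x^1,\dots,x^j$.

We will use the Gaussian Poincar\'e inequality, which states that $\Var\phi(g)\le\E\|\nabla\phi(g)\|_2^2$ for a standard Gaussian vector $g$ and a Lipschitz function $\phi$. We will also use von Neumann's inequality $|\ip{M,M'}|\le\sum_i\sigma_i(M)\sigma_i(M')$, where the singular values $\sigma_i$ are in decreasing order.

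Let $\gamma$ be a centred Gaussian vector whose covariance matrix $\Sigma$ has diagonal at most $1$. Its \emph{sine rounding} is the vector $y$ with entries $y_v=e^{(\Sigma_{vv}-1)/2}\sin\gamma_v\in[-1,1]$.

\begin{lemma}\label{lem:sine}
We have $\E y=0$, $\E y_uy_v=e^{-1}\sinh\Sigma_{uv}$ and $\E yy^T\preceq\|\Sigma\|I$. If $3\le|J|\le k$, then $|\E\prod_{v\in J}y_v|\lesssim\sum_{u\ne v\in J}\Sigma_{uv}^2$. If $\gamma=Rg$ for a standard Gaussian vector $g$, then $\E yg^T=e^{-1/2}R$.
\end{lemma}

\begin{proof}
We have
\[
\E\prod_{v\in J}\sin\gamma_v=(2\mathrm i)^{-|J|}\sum_{\epsilon\in\{\pm1\}^J}\Big(\prod_{v\in J}\epsilon_v\Big)\exp\Big(-\frac12\sum_{v\in J}\Sigma_{vv}-\sum_{\{u,v\}\subseteq J}\epsilon_u\epsilon_v\Sigma_{uv}\Big).
\]
With two factors, possibly equal, this computation gives the formula for $\E y_uy_v$. The bound on $\E yy^T$ follows from \eqref{eq:schur} and the power series of $\sinh$. If $|J|\ge3$, expand the exponential in the off-diagonal entries: the constant and linear terms cancel in the sum over $\epsilon$. The last assertion follows from Gaussian integration by parts, as $\E\cos\gamma_v=e^{-\Sigma_{vv}/2}$.
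\end{proof}

\begin{lemma}\label{lem:fourth}
Let $g,g^1,\dots,g^j$ be independent standard Gaussian vectors.
\begin{enumerate}
\item[(i)] If $M=\sum_ig_iB_i$ for fixed matrices $B_i$, and $\|\E MM^T\|,\|\E M^TM\|\le s$, then $\E(MM^T)^2\preceq3s\,\E MM^T$.
\item[(ii)] Let $Y$ be a tensor of order $j+2$ in which every flattening separating the last two indices has operator norm at most $\sigma$. Then the matrix $M=Y(g^1,\dots,g^j)$ satisfies $\E\|M\|_4^4\le3^j\sigma^2\|Y\|_2^2$. Moreover, every row or column $w$ of $M$ satisfies $\E\|w\|_2^4\le3^j(\E\|w\|_2^2)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a vector $a$, Wick's formula gives
\[
\E\|MM^Ta\|_2^2=\Big\|\sum_iB_iB_i^Ta\Big\|_2^2+\sum_{i,l}\|B_lB_i^Ta\|_2^2+\sum_{i,l}\ip{B_lB_i^Ta,B_iB_l^Ta}.
\]
The third term is at most the second by Cauchy--Schwarz, and each of the first two is at most $s\,a^T(\E MM^T)a$. This proves (i). Summing over an orthonormal basis of vectors $a$ gives $\E\|M\|_4^4\le\|B'\|_4^4+2\|B''\|_4^4$, where $B'$ and $B''$ are the block row and the block column formed by the $B_i$. Applying this to $g^1,\dots,g^j$ in turn bounds $\E\|M\|_4^4$ in (ii) by $3^j\|B\|_4^4$ for some flattening $B$ of $Y$ separating the last two indices, and $\|B\|_4^4\le\|B\|^2\|B\|_2^2$. The last assertion is the case of a matrix with a single row or column.
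\end{proof}

\begin{definition}[Truncation]\label{def:trunc}
Given a matrix $M$ and $\sigma,\rho>0$, write $M=M'+M''$, where $M''$ is the part of the singular value decomposition with singular values greater than $\sigma$. Let $J$ be the coordinate projection onto $\{v:\|M_v\|_2>\rho\}$. The \emph{$(\sigma,\rho)$-truncation} of $M$ is $\widehat M=(I-J)M'$.
\end{definition}

Truncation is an odd map, and it neither increases a singular value nor enlarges the row space. We have $\|\widehat M\|\le\sigma$ and $\|\widehat M_v\|_2\le\min(\rho,\|M_v\|_2)$, and
\begin{equation}\label{eq:trunc}
M-\widehat M=M''+JM'=(I-J)M''+JM,\qquad M''M''^T\preceq\sigma^{-2}(MM^T)^2.
\end{equation}

\section{A polynomial bound for cuts in hypergraphs}\label{sec:poly}

In Sections \ref{sec:poly}--\ref{sec:cubic}, $H$ is a $k$-uniform multihypergraph with vertex set $V$ and $m\geq1$ edges, $S=\surp_r(H)$, and $(r,k)\notin\{(2,2),(2,3)\}$. We write $\deg(J)$ for the number of edges containing a set $J$. The \emph{codegree matrix} $A$ has zero diagonal and $A_{uv}=\deg(\{u,v\})$ for $u\neq v$.

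\begin{lemma}\label{lem:poly}
There are constants $d$ and $c_2,\dots,c_d$, depending only on $r$ and $k$, with $c_2<0$ and $c_d\ne0$, such that
\[
f(x):=\sum_{j=2}^dc_j\sum_{|J|=j}\deg(J)\prod_{v\in J}x_v\le S\qquad\text{for all }x\in[-1,1]^V.
\]
Here $4\le d\le k$ if $r\ge4$ or $k\ge r+2$, and $d=3$ if $r=3$ and $k\in\{3,4\}$.
\end{lemma}

\begin{proof}
Let $a\in[-1/r,1/r]^r$ be a non-zero vector with sum zero, and write $a(I)=\sum_{i\in I}a_i$. Independently give each vertex $v$ the colour $i$ with probability $1/r+x_va_i$. By inclusion--exclusion, an edge $e$ is cut with probability $\sum_{I\subseteq[r]}(-1)^{r-|I|}\prod_{v\in e}(|I|/r+x_va(I))$. A monomial of degree $j$ has coefficient $c_j=\Phi_j(a,\dots,a)$ in this expression, where
\[
\Phi_j(a^1,\dots,a^j)=\sum_{I\subseteq[r]}(-1)^{r-|I|}(|I|/r)^{k-j}\prod_{i=1}^ja^i(I).
\]
By the symmetry between the colours, $c_1=0$ and $c_2$ is a fixed multiple of $\|a\|_2^2$. Let $d$ be the largest index with $c_d\neq 0$. Then $f(x)$ is the expected surplus of our cut, so $f(x)\le S$.

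Let $b=e_1-e_2\in\R^r$. For even $j\geq2$, inclusion--exclusion shows that $-\frac12\Phi_j(b,\dots,b)$ is the probability that $k-j$ uniformly random colours avoid $2$ and include all of $3,\dots,r$. Hence $c_2<0$, and if $k\ge r+2$ we can arrange that $c_4\ne0$. If $r\ge4$ and $b'=e_3-e_4$, then $\frac14\Phi_4(b,b,b',b')$ is the probability that $k-4$ random colours avoid $2$ and $4$ and include all of $5,\dots,r$, which is positive. By polarization, we can again choose $a$ with $c_4\ne0$. Finally, if $r=3$, then $c_3=3^{3-k}(1+2^{k-3})\sum_ia_i^3$ can be made non-zero, and if also $k=4$, then the terms $I$ and $[3]\setminus I$ cancel in $c_4$.
\end{proof}

Let $\cH(x)$ be the Hessian of $f$ at $x$. It has zero diagonal, and $|\cH(x)_{uv}|\lesssim A_{uv}$ on the cube.

\begin{lemma}\label{lem:second}
We have $\|A\|_1\lesssim S$. Moreover, if $x\in[-1/2,1/2]^V$ and $\Sigma\succeq0$ has diagonal at most $1$, then
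\[
\ip{A,\Sigma\circ\Sigma}\lesssim S\|\Sigma\|,\qquad \ip{\cH(x),\Sigma}\lesssim S-f(x)+S\|\Sigma\|,\qquad\|\cH(x)\|_1\lesssim2S-f(x).
\]
\end{lemma}

\begin{proof}
Let $y$ be the sine rounding of a Gaussian vector with covariance $\Sigma$. Expanding the contribution of each edge and using Lemma \ref{lem:sine}, we get
\begin{equation}\label{eq:second}
S\ge\E f(x+y/2)=f(x)+\frac1{8e}\ip{\cH(x),\Sigma}+O(\ip{A,\Sigma\circ\Sigma}).
\end{equation}
Take $x=0$ and $\Sigma=\eps P$, where $P$ projects onto the negative eigenspace of $A$. Since $\cH(0)=c_2A$ and $\tr A=0$, we have $\ip{\cH(0),\Sigma}=\eps|c_2|\|A\|_1/2$. Also $\ip{A,\Sigma\circ\Sigma}\le\eps^2\|A\|_1$ by \eqref{eq:schur}. A small constant $\eps$ therefore gives $\|A\|_1\lesssim S$. The first two displayed bounds now follow from \eqref{eq:schur} and \eqref{eq:second}. For the third, let $\Sigma$ project onto the positive eigenspace of $\cH(x)$.
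\end{proof}

Put $K=(A^2)^{1/2}$, so that $\tr K\lesssim S$, $A\preceq K$ and $A_{uv}\le\sqrt{K_{uu}K_{vv}}$. We also put
\[
n=m/S,
\]
which plays the role of the number of vertices. Note that $n\lesssim m$, because $S\gtrsim\|A\|_1\ge1$. Our lower bounds are trivial if $n$ is bounded, so we assume that $n$, and hence $m$, is large.

\begin{lemma}\label{lem:delete}
There is a constant $\eps>0$ such that every set $B$ of at most $\eps n$ vertices is disjoint from at least $\eps m$ edges.
\end{lemma}

\begin{proof}
Let $x_v=\theta$ on $B$ and $x_v=-\theta/k$ elsewhere. An edge with exactly one vertex in $B$ contributes $\delta=c_2\theta^2\big(\binom{k-1}2k^{-2}-\frac{k-1}k\big)+O(\theta^3)$ to $f(x)$. Fix a small constant $\theta$ for which $\delta>0$. At most $\mathbf 1_B^TA\mathbf 1_B\le\|A\||B|\lesssim\eps m$ edges have two or more vertices in $B$. If fewer than $\eps m$ edges miss $B$, then $S\geq f(x)\ge\delta m-O(\eps m)$. For small $\eps$, this contradicts the assumption that $n$ is large.
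\end{proof}

Let $C_0$ be a large constant and let $D=C_0S/n$. Let $U_0$ be the set of vertices $v$ with degree at most $C_0S$ and $K_{vv}\le D$. Then $|V\setminus U_0|\le\eps n/2$, and all pairs in $U_0$ have codegree at most $D$. For $U\subseteq U_0$, let $T_U$ be the symmetric tensor indexed by $U^d$ whose entry at $(v_1,\dots,v_d)$ is $\deg(\{v_1,\dots,v_d\})$ if the $v_i$ are distinct, and $0$ otherwise. Set
\[
N(U)=\|T_U\|_2^2,\qquad\Delta(U)=\max\Big\{\max_{v\in U}G_1(T_U)_{vv},\ N(U)/n,\ D^2\Big\}.
\]
The next lemma takes care of irregular multiplicities.

\begin{lemma}\label{lem:greedy}
Let $\Lambda\ge1$, and suppose that $N(U)\lesssim S\sqrt{\Lambda\Delta(U)}$ for all $U\subseteq U_0$. Then some $U\subseteq U_0$ spans $\Omega(m)$ edges and has $N(U)\lesssim\Lambda S^2/n=\Lambda S^3/m$.
\end{lemma}

\begin{proof}
Start with $U=U_0$. If $\Delta(U)$ equals $N(U)/n$ or $D^2$, then $N(U)\lesssim\Lambda S^2/n$ and we stop. Otherwise, we can delete a vertex so that $N(U)$ decreases by at least $\Delta(U)\gtrsim N(U)^2/(\Lambda S^2)$. Then $1/N(U)$ increases by $\Omega(1/(\Lambda S^2))$. Hence $N(U)\lesssim\Lambda S^2/n$ after at most $\lfloor\eps n/2\rfloor$ steps, and Lemma \ref{lem:delete} shows that $U$ still spans $\eps m$ edges.
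\end{proof}

\textbf{The dyadic decomposition.} Given $U\subseteq U_0$, abbreviate $T=T_U$, $N=N(U)$ and $\Delta=\Delta(U)$. Let $\beta=G_1(T)/\Delta$, so that $\beta_{vv}\le1$ and $\tr\beta\le n$. Let $P_0$ be the spectral projection of $\beta$ for the interval $[0,2)$, and let $P_i$ be that for $[2^i,2^{i+1})$ when $i\ge1$. We write $P_{\ge i}=\sum_{j\ge i}P_j$, and so on. Then $2^iP_{\ge i}$ has diagonal at most $1$ for every $i\geq0$. Define
\[
Y_i=(P_{\ge i}^{\ot(d-2)}\ot P_i\ot P_{\le i})T,\qquad N_i=\|Y_i\|_2^2=\ip{T,Y_i}.
\]
Every tuple $(i_1,\dots,i_d)$ can be sorted into decreasing order. Thus the symmetry of $T$ and \eqref{eq:gram} give
\begin{equation}\label{eq:dyadic}
N\lesssim\sum_iN_i,\qquad\sum_iN_i\le N,\qquad G_{d-1}(Y_i)\preceq\Delta\beta P_i,\qquad G_d(Y_i)\preceq\Delta\beta P_{\le i}.
\end{equation}
In particular, the last two Gram matrices have norm at most $2^{i+1}\Delta$ and diagonal at most $\Delta$.

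\section{Degree at least four: tight lower bound}\label{sec:high}

Theorem \ref{thm:main} will follow from an estimate for a single scale of the dyadic decomposition.

\begin{proposition}\label{prop:scale}
Let $d\ge4$, $U\subseteq U_0$, $i\ge0$ and $t=2^i$. For every $\theta\in(0,1]$, we have
\[
N_i\lesssim\frac{S\sqrt\Delta}{\theta\sqrt t}+\theta N.
\]
\end{proposition}

\begin{proof}
Vectors and matrices indexed by $U$ are extended to $V$ by zeros. Let $Q=P_{\ge i}$, and let $g^1,\dots,g^{d-2}$ be independent standard Gaussian vectors in $\R^U$. Let $x^j$ be the sine rounding of $\sqrt t\,Qg^j$, and set $x=\frac1{2d}\sum_jx^j$.

We first bound the losses caused by $x$. By Lemma \ref{lem:sine} and independence, $\E x_ux_v=ctQ_{uv}+O((tQ_{uv})^2)$ for a constant $c$, and $|\E\prod_{v\in J}x_v|\lesssim\sum_{u\ne v\in J}(tQ_{uv})^2$ for $3\le|J|\le k$. Therefore, by Lemma \ref{lem:second},
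\begin{equation}\label{eq:loss}
|\E f(x)|\lesssim St\qquad\text{and}\qquad\E\|\cH(x)\|_1\lesssim St.
\end{equation}
The same estimates give $\E\cH(x)_{uv}=c_2A_{uv}+O(\sum_{e\ni u,v}\sum_{a\ne b\in e}|tQ_{ab}|)$ for $u\neq v$. So if $\Gamma\succeq0$ has diagonal at most $1$ and $\|\Gamma\|\le t$, then the AM--GM inequality yields
\begin{equation}\label{eq:mean}
|\ip{\E\cH(x),\Gamma}|\lesssim|\ip{A,\Gamma}|+\ip{A,\Gamma\circ\Gamma}+\ip{A,tQ\circ tQ}\lesssim St.
\end{equation}

Next we construct a matrix which correlates with $\cH(x)$. Let $M=Y_i(g^1,\dots,g^{d-2})$, with rows indexed by the last index of $Y_i$. A flattening of $T$ with at least two indices on each side is a non-negative matrix with row and column sums $O(D)$, so its norm is $O(D)=O(\sqrt\Delta)$. Projections do not increase this norm. The other flattenings of $Y_i$ which separate the last two indices are bounded in \eqref{eq:dyadic}. Hence Lemma \ref{lem:fourth} gives
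\[
\E\|M\|_4^4\lesssim t\Delta N\qquad\text{and}\qquad\sum_v\E\|M_v\|_2^4\lesssim\Delta N.
\]
Let $\widehat M$ be the $(\sqrt{t\Delta}/\theta,\sqrt\Delta/\theta)$-truncation of $M$. By \eqref{eq:trunc}, $\E\|M-\widehat M\|_2^2\lesssim\theta^2N$. Set
\[
W=\mu\theta\widehat M/\sqrt\Delta,\qquad\text{where }\mu=1\text{ if }d=4\text{ and }\mu=t^{-1/2}\text{ if }d\ge5.
\]
Then $WQ=W$, $\|W\|\le\mu\sqrt t$, and the rows of $W$ have length at most $1$. Apply Lemma \ref{lem:second} with $\Sigma=\frac14(\sqrt t\,Q\pm W)(\sqrt t\,Q\pm W)^T$ and take expectations. By \eqref{eq:loss} and \eqref{eq:mean},
\begin{equation}\label{eq:key}
\sqrt t\,|\E\ip{\cH(x),W}|\lesssim St+|\E\ip{\cH(x),WW^T}|.
\end{equation}

Consider the left-hand side. The matrix $W$ is odd in each $g^j$. On $U\times U$, the part of $\cH(x)$ which is odd in each $g^j$ is a non-zero constant times $T(x^1,\dots,x^{d-2})$. By Lemma \ref{lem:sine},
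\[
\E\ip{T(x^1,\dots,x^{d-2}),M}=(t/e)^{(d-2)/2}N_i,\qquad\E\|T(x^1,\dots,x^{d-2})\|_2^2\le t^{d-2}N.
\]
By Cauchy--Schwarz, replacing $M$ by $\widehat M$ changes the first expectation by $O(t^{(d-2)/2}\theta N)$. Since $\mu t^{(d-1)/2}\ge t^{3/2}$, there is a constant $C$ such that
\begin{equation}\label{eq:gain}
\sqrt t\,|\E\ip{\cH(x),W}|\gtrsim\theta t^{3/2}(N_i-C\theta N)/\sqrt\Delta.
\end{equation}

For the right-hand side of \eqref{eq:key}, we claim that
\begin{equation}\label{eq:error}
|\E\ip{\cH(x),WW^T}|\lesssim St+\theta^2t^{3/2}N/\sqrt\Delta.
\end{equation}
If $d\ge5$, this follows from \eqref{eq:loss} and $\|W\|\le1$. Let $d=4$. By \eqref{eq:mean}, we may replace $\cH(x)$ by $\cH(x)-\E\cH(x)$. The part which is linear in $x$ contributes nothing, since negating both $g^1$ and $g^2$ negates $x$ and preserves $WW^T$. What remains on $U\times U$ is a constant times $T(x,x)-\E T(x,x)$. The vector $x$ is a $\sqrt t$-Lipschitz function of $(g^1,g^2)$, and $\E xx^T\preceq tI$. So the Poincar\'e inequality gives $\Var(x^TBx)\le4t\,\E\|Bx\|_2^2\le4t^2\|B\|_2^2$ for every symmetric matrix $B$. Summing over the slices of $T$, we get $\E\|T(x,x)-\E T(x,x)\|_2^2\le4t^2N$. On the other hand,
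\[
\E\|WW^T\|_2^2\le\theta^4\Delta^{-2}\E\|M\|_4^4\lesssim\theta^4tN/\Delta.
\]
Now \eqref{eq:error} follows from Cauchy--Schwarz. Substituting \eqref{eq:gain} and \eqref{eq:error} into \eqref{eq:key} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:scale} with $\theta=\delta2^{-i/4}$ and sum over $i$. By \eqref{eq:dyadic}, we get $N\lesssim S\sqrt\Delta/\delta+\delta N$. Taking $\delta$ to be a small constant shows that $N(U)\lesssim S\sqrt{\Delta(U)}$ for all $U\subseteq U_0$. By Lemma \ref{lem:greedy}, some $U$ spans $\Omega(m)$ edges and has $N(U)\lesssim S^3/m$. The entries of $T_U$ are non-negative integers with sum $\Omega(m)$, so $N(U)\gtrsim m$. Thus $S^3\gtrsim m^2$.
\end{proof}

\section{Degree three: tight lower bound}\label{sec:cubic}

In this section $d=3$, and we prove Theorem \ref{thm:cubic}. Set
\[
h=\lfloor(\log\log m)/20\rfloor,\qquad\tau=2^h,\qquad L=(\log m)/h.
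\]
Note that $e^{-\Omega(\tau)}$ is smaller than any fixed power of $1/\log m$. We work on a set $U\subseteq U_0$, write $T=T_U$, and restrict $K$ to $U\times U$. Since $f(x)\le S$ and $f(-x)\le S$, we have $|T(x,x,x)|\lesssim S+x^TKx$ on the cube. By polarization,
\begin{equation}\label{eq:cubic}
|T(x,y,z)|\lesssim S+x^TKx+y^TKy+z^TKz\qquad\text{for all }x,y,z\in[-1,1]^U.
\end{equation}

\subsection{A rounding lemma for tensors}

\begin{definition}
Let $s\ge1$. A pair $(F,W)$, consisting of a matrix and a tensor of order three with all indices in $U$, is \emph{$s$-admissible} if $FF^T$, $G_2(W)$ and $G_3(W)$ have operator norm $O(s)$, and $FF^T$ and $G_3(W)$ have diagonal entries $O(1)$. For $\Gamma\succeq0$, let
\[
\cost_s(\Gamma)=\ip{K,\Gamma}/s+\sum_vK_{vv}\Gamma_{vv}^2,
\]
and let $\cost_s(F,W)=\cost_s(FF^T)+\cost_s(G_3(W))$.
\end{definition}

Every admissible pair has cost $O(S)$. In our applications, the costs will be $O(S)$ even when summed over all scales.

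\begin{lemma}\label{lem:test}
Let $(F,W)$ be $s$-admissible, let $\lambda>0$, and let $Q$ be an orthogonal projection with $sQ_{vv}\le\lambda^2/\tau$ for all $v$. Then
\[
s^{-1/2}|\ip{T,(Q\ot F\ot I)W}|\lesssim\lambda\big(S/s+\cost_s(F,W)\big)+S/\lambda+e^{-\Omega(\tau)}\|T\|_2\|W\|_2.
\]
\end{lemma}

\begin{proof}
After scaling $F$ and $W$, we may assume that the implicit constants in the definition of admissibility are $1$.

\emph{Step 1: rounding two indices.} We claim that if $x\in[-1,1]^U$, and $M$ is a matrix with $\|M\|^2\lesssim s$ and rows of length $O(1)$, then
\begin{equation}\label{eq:krivine}
|\ip{T(x),FM^T}|\lesssim S+x^TKx+s\cost_s(FF^T)+s\cost_s(MM^T).
\end{equation}
We may assume that the rows of $M$ have length at most $1$. Write $\arcsinh(w/2)=\sum_{l\text{ odd}}b_lw^l$, so that $\sum_l|b_l|w^l=\arcsin(w/2)$. The vectors $\bigoplus_l|b_l|^{1/2}F_u^{\ot l}$ and $\bigoplus_l\operatorname{sgn}(b_l)|b_l|^{1/2}M_v^{\ot l}$, for $u,v\in U$, have length at most $1$. Let $(y,z)$ be the sine rounding of a Gaussian vector whose covariance is their Gram matrix. Then $\E yz^T=FM^T/(2e)$, and $\E yy^T$ is obtained by applying $e^{-1}\sinh(\arcsin(w/2))$ to the entries of $FF^T$. This is an odd power series with summable non-negative coefficients, so \eqref{eq:schur} gives $\E y^TKy\lesssim s\cost_s(FF^T)$. The analogous bound holds for $z$, and \eqref{eq:krivine} follows from \eqref{eq:cubic}.

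\emph{Step 2: truncation.} Let $g$ be a standard Gaussian vector. For a matrix-valued function $M$ of $g$, put $\Psi(M)=\E\ip{T(Qg),FM^T}$. Let $\gamma_v=G_3(W)_{vv}\le1$ and $\kappa=\cost_s(G_3(W))$. Let $\mathcal M$ be the compact, symmetric set of linear functions $M$ of $g$ with
\[
\|\E MM^T\|\le s,\qquad\|\E M^TM\|\le s,\qquad\E\|M_v\|_2^2\le\gamma_v\ \text{ for all }v,\qquad\ip{K,\E MM^T}\le s\kappa.
\]
The matrix $W(g)$, with rows indexed by the third index, lies in $\mathcal M$, and $\Psi(W(g))=\ip{T,(Q\ot F\ot I)W}$. It therefore suffices to bound $\Psi(M)$, where $M$ maximizes $\Psi$ on $\mathcal M$.

Let $\widehat M$ be the $(10\sqrt s,10)$-truncation of $M$, and let $R=M-\widehat M$. In the notation of Definition~\ref{def:trunc}, Lemma \ref{lem:fourth} gives $\E J_{vv}\le3\cdot10^{-4}\gamma_v^2$. By Cauchy--Schwarz, $\E J_{vv}\ip{M_v,a}^2\le0.03\,\E\ip{M_v,a}^2$ for every vector $a$. Combining these facts with Lemma \ref{lem:fourth}(i) and \eqref{eq:trunc}, we obtain
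\[
\E RR^T\preceq0.06\big(\E MM^T+s\diag(\gamma_v^2)\big),\qquad\E R^TR\preceq0.06\,\E M^TM,\qquad\E\|R_v\|_2^2\le0.06\gamma_v.
\]
Here the first bound uses $R=M''+JM'$, and the other two use $R=(I-J)M''+JM$. By Bessel's inequality, the linear part $R^\circ=\sum_ig_i\E[g_iR]$ satisfies the same bounds, so $2R^\circ\in\mathcal M$. Hence $\Psi(R)=\Psi(R^\circ)\le\Psi(M)/2$, that is, $\Psi(M)\le2\Psi(\widehat M)$. The first bound and $\E\|\widehat M_v\|_2^4\le3\gamma_v^2$ also give $\E\cost_s(\widehat M\widehat M^T)\lesssim\kappa$.

\emph{Step 3: rounding the first index.} Let $\alpha=\sqrt s/\lambda$. Let $x$ be obtained from $\alpha Qg$ by moving each coordinate to the nearest point of $[-1,1]$, and let $x'=\alpha Qg-x$. Both vectors have mean zero. The coordinates of $\alpha Qg$ have variance at most $1/\tau$, so the Poincar\'e inequality gives $\E xx^T\preceq\alpha^2I$ and $\E x'x'^T\preceq2\alpha^2e^{-\tau/2}I$. Apply \eqref{eq:krivine} to $x$ and Cauchy--Schwarz to $x'$. As $\E\|F\widehat M^T\|_2^2\le s\sum_v\gamma_v=s\|W\|_2^2$, we get
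\[
\alpha\Psi(\widehat M)\lesssim S+\alpha^2S+s\cost_s(F,W)+\alpha e^{-\tau/4}\sqrt s\,\|T\|_2\|W\|_2.
\]
Dividing by $\alpha\sqrt s$ finishes the proof.
\end{proof}

Our first application already gives $S\gtrsim m^{2/3}/(\log m)^{1/3}$.

\begin{lemma}\label{lem:weak}
Some $U\subseteq U_0$ spans $\Omega(m)$ edges and has $\|T_U\|_2^2\lesssim S^3(\log m)/m$.
\end{lemma}

\begin{proof}
Take any $U\subseteq U_0$ and its dyadic decomposition, in which $P_i=0$ unless $i\lesssim\log m$. For each such $i$, apply Lemma \ref{lem:test} with $s=2^i$, $F=\sqrt s\,P_i$, $W=Y_i/\sqrt\Delta$, $Q=P_{\ge i}$ and $\lambda=\sqrt{\log m}$. The pair is admissible by \eqref{eq:dyadic}, and the left-hand side in the lemma is $N_i/\sqrt\Delta$. The cost is $O(S)$ for $i=0$. For $i\ge1$ it is at most
\[
\ip{K,P_i}+D\tr(\beta P_i)+\sum_{j\le i}2^{j+1-i}\ip{K,P_j}+DN_i/\Delta.
\]
The sum of the costs is thus $O(S+\tr K+Dn)=O(S)$. Summing over $i$ gives $N\lesssim S\sqrt{\Delta\log m}+o(N)$, and we conclude by Lemma \ref{lem:greedy}.
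\end{proof}

\subsection{Grouping the scales}

Fix $U$ as in Lemma \ref{lem:weak}, and let $Z$ be the indicator tensor of the support of $T$. Then $\ip{T,Z}\gtrsim m$ and $\|Z\|_2^2\lesssim m$. We now make a coarser decomposition of $Z$, for which we reuse the symbols $\Delta$, $\beta$ and $P$. Since the vertices in $U$ have degree $O(S)$, we can choose $\Delta=\Theta(S)$ such that $\beta=G_1(Z)/\Delta$ has diagonal at most $1$. Note that $\tr\beta\lesssim n$.

For some $t_1\in\{2,4,\dots,2^h\}$, set $t_a=t_1\tau^{a-1}$ for all $a\ge0$. Let $P_0$ be the spectral projection of $\beta$ for $[0,t_1)$, and let $P_a$ be that for $[t_a,t_{a+1})$ when $a\ge1$. Only the first $O(L)$ of these can be non-zero, and we only consider those. For every $a\geq 0$, the matrix $t_aP_{\ge a}$ has diagonal at most $1$. Summing over the eigenvalues $\mu$ of $\beta$, we have $\sum_{j\ge1}2^{j/2}\sum_{\mu\ge2^j}\mu^{1/2}\lesssim\tr\beta$. So by averaging, we can choose $t_1$ such that
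\begin{equation}\label{eq:boundary}
\sum_{a\ge1}\omega_a\lesssim m/h,\qquad\text{where }\ \omega_a=\Delta\sqrt{t_a}\,\tr(\beta^{1/2}P_{\ge a}).
\end{equation}

Define
\[
X_a=\big((3P_{>a}+P_a)\ot P_a\ot P_a\big)Z,\qquad X'_a=\big((6P_{>a}+3P_a)\ot P_a\ot P_{<a}\big)Z.
\]
Sorting triples of scales by their median and using the symmetry of $T$ and $Z$, we have
\begin{equation}\label{eq:median}
\ip{T,Z}=\sum_a\ip{T,X_a+X'_a}.
\end{equation}
For $X\in\{X_a,X_a'\}$, the matrices $G_2(X)$ and $G_3(X)$ have norm $O(t_{a+1}\Delta)$ and diagonal $O(\Delta)$, by \eqref{eq:gram}. For $a\ge1$, let
\[
d_a(v)=(\beta P_a)_{vv}+\big(G_3(X_a)+G_3(X'_a)\big)_{vv}/\Delta,\qquad V_a=\{v:d_a(v)>\tau^{-2}\}.
\]
Then $d_a(v)\lesssim1$ and $\sum_{a,v}d_a(v)\lesssim n$, so $\sum_a|V_a|\lesssim\tau^2n$. Call $a$ \emph{regular} if $a\ge1$ and $|V_a|\le n/\tau^3$. All but $O(\tau^5)$ indices are regular. Let $E_a$ be the coordinate projection onto $V_a$, let $\bar E_a=I-E_a$, and let $\Pi_a=I\ot E_a\ot E_a$.

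We bound \eqref{eq:median} in three parts. In the following claims, $X$ stands either for $X_a$ throughout or for $X'_a$ throughout. We call a term \emph{negligible} if it is $O(\|T\|_2\sqrt m/\log^2m)$. By the choice of $U$,
\begin{equation}\label{eq:frob}
\|T\|_2\sqrt{m/h}\lesssim\sqrt{S^3L}.
\end{equation}
In particular, $O(L)$ negligible terms add up to $O(\sqrt{S^3L})$.

\begin{claim}\label{cl:one}
The sum of $|\ip{T,X}|$ over the indices $a$ which are not regular is $O(\sqrt{S^3L})$.
\end{claim}

\begin{proof}
Apply Lemma \ref{lem:test} with $s=t_{a+1}$, $F=\sqrt{t_a}P_a$, $W=X/\sqrt\Delta$, $Q=P_{\ge a}$ and $\lambda=\tau$. Up to a negligible term, this gives $|\ip{T,X}|\lesssim\tau^{3/2}S\sqrt\Delta$. It remains to note that $\tau^{13/2}\lesssim\sqrt L$.
\end{proof}

\begin{claim}\label{cl:two}
The sum of $|\ip{T,X-\Pi_aX}|$ over the regular indices $a$ is $O(\sqrt{S^3L})$.
\end{claim}

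\begin{proof}
Let $s=t_{a+1}$ and $Q=P_{\ge a}$. We have $X-\Pi_aX=(I\ot\bar E_a\ot I)X+(I\ot E_a\ot\bar E_a)X$. As $X_a$ is symmetric in its last two indices, it suffices to bound $\ip{T,Y}$ for the following tensors $Y$, each of which equals $\sqrt{\Delta/s}\,(Q\ot F\ot I)W$ for the given pair $(F,W)$.
\begin{itemize}
\item For $Y=(I\ot\bar E_a\ot B)X$ with $B\in\{I,E_a\}$, take
\[
F=\sqrt s\,\bar E_aP_a,\qquad W=(I\ot I\ot B)X/\sqrt\Delta.
\]
\item For $Y=(I\ot E_a\ot\bar E_a)X'_a$, take
\[
F=E_a\beta^{1/2}P_a,\qquad W=\sqrt{s/\Delta}\,(I\ot\beta^{-1/2}P_a\ot\bar E_a)X'_a,
\]
where $\beta$ is inverted on the range of $P_a$.
\end{itemize}
In both cases $FF^T$, $G_2(W)$ and $G_3(W)$ have norm $O(s)$ by \eqref{eq:gram}. In the second case, this uses $G_2(X'_a)\preceq36\Delta\beta P_a$ and $\|G_3(X'_a)\|\le36t_a\Delta$. Moreover, the diagonal entries of $FF^T$ and $G_3(W)$ at $v$ are at most $d_a(v)$ if $v\in V_a$, and at most $\tau d_a(v)$ otherwise. Hence their squares are $O(d_a(v))$, and both matrices have trace $O(\tau n)$.

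To make the costs summable, we project away the largest eigenvalues of $K$. Let $R$ be the spectral projection of $K$ for $[Ds\log^{10}m,\infty)$. It has diagonal at most $1/(s\log^{10}m)$ and rank $O(n/(s\log^{10}m))$. Put $\widetilde F=(I-R)F$ and $\widetilde W=(I\ot I\ot(I-R))W$. This replaces $Y$ by $\widetilde Y=(I\ot(I-R)\ot(I-R))Y$. Since $\|G_2(Y)\|,\|G_3(Y)\|\lesssim s\Delta$, we have $\|Y-\widetilde Y\|_2^2\lesssim s\Delta\operatorname{rank}R\lesssim m/\log^{10}m$. So $\ip{T,Y-\widetilde Y}$ is negligible.

The projection changes the length of each row of $F$ and of $W_{(3)}$ by $O(\log^{-5}m)$. Thus $(\widetilde F,\widetilde W)$ is $s$-admissible. Let $k_a$ be the sum of the eigenvalues of $K$ in $[Ds/\log^2m,Ds\log^{10}m)$. Using the norm bounds for these eigenvalues and the trace bounds for the smaller ones, we get
\[
\cost_s(\widetilde F,\widetilde W)\lesssim k_a+\frac{D\tau n}{\log^2m}+D\sum_vd_a(v)+\frac S{\log^{20}m}.
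\]
As $\log m=\tau^{O(1)}$, each eigenvalue of $K$ is counted in $O(1)$ of the $k_a$. Hence these costs sum to $O(S)$. Lemma \ref{lem:test} applies with $\lambda=\sqrt L$, because $sQ_{vv}\le\tau\le L/\tau$. Up to negligible terms, it gives
\[
\sum_a|\ip{T,\widetilde Y}|\lesssim\sqrt\Delta\sum_a\Big(\sqrt L\big(S/t_{a+1}+\cost_s(\widetilde F,\widetilde W)\big)+S/\sqrt L\Big)\lesssim S\sqrt{\Delta L}.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:three}
The sum of $|\ip{T,\Pi_aX}|$ over the regular indices $a$ is $O(\sqrt{S^3L})$.
\end{claim}

\begin{proof}
All sums below are over regular $a$. As codegrees in $U$ are at most $D$,
\begin{equation}\label{eq:local}
\sum_a\|\Pi_aZ\|_2^2\lesssim D\sum_a|V_a|^2\lesssim Dn^2/\tau\lesssim m/h.
\end{equation}
Split $Z$ into the nine blocks $(I\ot P\ot P')Z$ with $P,P'\in\{P_{<a},P_a,P_{>a}\}$, and let $Y,Y'$ be two different blocks. There are $j\in\{2,3\}$ and $b\in\{a,a+1\}$ such that the $j$th index lies in the range of $P_{\ge b}$ for one of them, and in the range of $P_{<b}$ for the other. The $j$th flattening of the former has trace norm at most $\sqrt\Delta\tr(\beta^{1/2}P_{\ge b})$, and that of the latter has operator norm at most $\sqrt{t_b\Delta}$. Applying $\Pi_a$ increases neither norm, so $|\ip{\Pi_aY,\Pi_aY'}|\le\omega_a+\omega_{a+1}$. Consequently $\|\Pi_aY\|_2^2\le\ip{\Pi_aY,\Pi_aZ}+8(\omega_a+\omega_{a+1})$, which implies
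\[
\|\Pi_aY\|_2^2\le\|\Pi_aZ\|_2^2+16(\omega_a+\omega_{a+1}).
\]
The tensor $X$ is obtained from one block by applying a matrix of norm at most $6$ to the first index. So \eqref{eq:boundary} and \eqref{eq:local} give $\sum_a\|\Pi_aX\|_2^2\lesssim m/h$.

The matrix $(\Pi_aX)_{(2)}$ has norm $O(\sqrt{\tau t_a\Delta})$ and rank at most $Cn/t_a$ for a constant $C$. Apply von Neumann's inequality to this matrix and $T_{(2)}$. By Cauchy--Schwarz, the terms with $i\le n/(t_a\log^5m)$ have a negligible sum. The other non-zero terms have $i\in I_a:=(n/(t_a\log^5m),Cn/t_a]$, and their sum is at most $\|\Pi_aX\|_2(\sum_{i\in I_a}\sigma_i(T_{(2)})^2)^{1/2}$. Each $i$ lies in $O(1)$ of the intervals $I_a$. So, by Cauchy--Schwarz again, the sum of these bounds over $a$ is $O(\|T\|_2\sqrt{m/h})$. The claim follows from \eqref{eq:frob}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
By \eqref{eq:median} and Claims \ref{cl:one}--\ref{cl:three}, we have $m\lesssim\ip{T,Z}\lesssim\sqrt{S^3L}$. Hence $S\gtrsim m^{2/3}L^{-1/3}$, as required.
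\end{proof}

\section{A new construction for $3$-cuts in $3$-graphs and $4$-graphs}\label{sec:upper}

In this section we prove Theorem \ref{thm:upper}. We use only the general notation from Section \ref{sec:prelim}, and $n$ now denotes the number of vertices. We will use the standard inequalities of Hoeffding and Bernstein (see \cite[Chapter 2]{Ve}).

\subsection{The construction}

Let $\ell$ be a large integer, and let $q$ be the largest power of $2$ with $q^{5q}\le2^{\ell/5}$. Our vertex set is $V=\mathbb F_2^\ell\times\mathbb Z_q^3$. Thus $n=2^\ell q^3$ and $q=\Theta(\log n/\log\log n)$. We call the first component of a vertex its \emph{position}, and its three coordinates in $\mathbb Z_q$ its \emph{labels}.

For $0\le a\le q$, let $t_a=q^{5a}$, and fix a chain of subspaces of $\mathbb F_2^\ell$ of sizes $t_0,\dots,t_q$. An \emph{$a$-cell} is the set of vertices whose positions lie in a given coset of the subspace of size $t_a$. The $q$-cells are called \emph{top cells}, and they have size $b=t_qq^3\le n^{1/4}$. Order the top cells arbitrarily, and divide $V$ into $q$ sets $V_1,\dots,V_q$ of equal size, each a union of top cells.

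The top cells form a vector space over $\mathbb F_2$, so any three distinct top cells extend uniquely to a quadruple of distinct top cells with sum zero. For each such quadruple and each cell $C$ in it, fix a bijection between the other three cells and the three labels. Call a set of vertices \emph{transversal} if its vertices lie in distinct top cells. A transversal triple determines a fourth top cell $C'$. The \emph{active label} of a vertex $v\in C$ in this triple is the label which the bijection for $C$ assigns to $C'$.

Let $x,y,z$ be a transversal triple, listed in the order of the top cells, and let $z\in V_a$. Its \emph{box} is $(X,Y,Z)$, where $X$ is the top cell of $x$, $Y$ is the $a$-cell of $y$, and $Z$ is the $(a-1)$-cell of $z$. The boxes partition the transversal triples, and the box determines which labels are active. For each box, independently choose three uniformly random permutations $\pi_1,\pi_2,\pi_3$ of $\mathbb Z_q$. A triple in this box with active labels $\alpha_1,\alpha_2,\alpha_3$ is \emph{good} if
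\[
\pi_1(\alpha_1)+\pi_2(\alpha_2)+\pi_3(\alpha_3)=0.
\]

For $k=3$, let $H_0$ consist of the good triples. For $k=4$, let $H_0$ consist of the transversal quadruples whose positions sum to zero and all of whose triples are good. In the latter case, every good triple lies in exactly one edge. Indeed, the position of the fourth vertex is determined, and hence so are the boxes of the other three triples. A different label of the fourth vertex is active in each of them, so exactly one choice of its labels makes all three good. In both cases, $H_0$ has $\Theta(n^3/q)$ edges. We will obtain $H$ by adding a few non-transversal edges to $H_0$.

\subsection{Cuts of $H_0$}

We view a $3$-cut as an assignment of a cube root of unity $\chi_v$ to every vertex $v$. Let
\[
\psi(u,v,w)=\tfrac49\operatorname{Re}(\chi_u\chi_v\chi_w)-\tfrac29\operatorname{Re}(\chi_u\bar\chi_v+\chi_u\bar\chi_w+\chi_v\bar\chi_w).
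\]
Then $\psi+2/9$ is the indicator of the event that the three colours are distinct. So an edge of size $3$ contributes $\psi$ to the surplus. A cut edge of size $4$ contains exactly two triples with three colours, so an edge of size $4$ contributes half the sum of $\psi$ over its triples.

For $B\subseteq V$, let $\sigma(B)=\sum_{v\in B}\chi_v$, and let $\sigma=\sigma(V)$. Call a partition $\cP$ of $V$ \emph{fine} if it refines the partition $\cP_{\rm top}$ into top cells. For such a partition, put
\[
\cE(\cP)=\sum_{B\in\cP}|\sigma(B)|^2,\qquad\Gamma(\cP)=\sum_{B\in\cP}\ \sum_{u,v\in B}\ \sum_{w\in V}\psi(u,v,w).
\]
Expanding, we find that
\[
\Gamma(\cP)=\sum_{B\in\cP}\Big(\tfrac49\operatorname{Re}(\sigma(B)^2\sigma)-\tfrac29n|\sigma(B)|^2-\tfrac49|B|\operatorname{Re}(\sigma(B)\bar\sigma)\Big).
\]
Since $\sum_B|B|^2\le nb$, the Cauchy--Schwarz and AM--GM inequalities give
\begin{equation}\label{eq:cross}
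\sum_{B\in\cP}|B||\sigma(B)||\sigma|\le n\cE(\cP)/36+9b|\sigma|^2.
\end{equation}
If $|\sigma|\le n/4$, then the first term in each summand of $\Gamma(\cP)$ is at most $n|\sigma(B)|^2/9$. Otherwise $n\cE(\cP)\le n^2b\le16b|\sigma|^2$. In either case,
\begin{equation}\label{eq:Gamma}
|\Gamma(\cP)|\lesssim n\cE(\cP)+b|\sigma|^2\qquad\text{and}\qquad\Gamma(\cP)\le-n\cE(\cP)/18+O(b|\sigma|^2).
\end{equation}

\begin{lemma}\label{lem:H0}
There are a choice of the permutations and non-negative weights $w_\cP$ on the fine partitions, with $\sum_\cP w_\cP=O(1)$, such that every $3$-cut of $H_0$ has surplus at most
\[
\frac nq\Big(O(n)-\Omega(|\sigma|^2)+\sum_\cP w_\cP\,\cE(\cP)\Big).
\]
\end{lemma}

\begin{proof}
It suffices to bound the sum of $\psi$ over the good triples. If we fix two vertices of a triple in a given box, then exactly a $1/q$ proportion of the choices for the third vertex are good. Hence
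\begin{equation}\label{eq:split}
\sum_{\text{good}}\psi=\frac1q\sum_{\text{transversal}}\psi+\frac49\operatorname{Re}\Phi,\qquad\text{where }\ \Phi=\sum_{\{x,y,z\}\text{ transversal}}\Big(\mathbf 1_{\{x,y,z\}\text{ good}}-\frac1q\Big)\chi_x\chi_y\chi_z.
\end{equation}
The sum of $\psi$ over $V^3$ is $\frac49\operatorname{Re}\sigma^3-\frac23n|\sigma|^2\le-\frac29n|\sigma|^2$. By inclusion--exclusion and \eqref{eq:Gamma},
\begin{equation}\label{eq:transversal}
6\sum_{\text{transversal}}\psi\le-\tfrac29n|\sigma|^2-3\Gamma(\cP_{\rm top})+O(nb^2)\le-\tfrac19n|\sigma|^2+O(n\cE(\cP_{\rm top})+n^2).
\end{equation}

It remains to bound $\Phi$. Let $\cP_{a,i}$ be the partition obtained by splitting every $a$-cell according to the $i$th label. Let $\cQ_i$ be the partition which agrees with $\cP_{a-1,i}$ on $V_a$ for each $a\in[q]$. Consider the boxes with $Z\subseteq V_a$ in which the active labels have given indices $i_1,i_2,i_3$. Their contribution to $\Phi$ is a real trilinear form $F$, not depending on the cut, evaluated at the three vectors
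\[
(\sigma(B))_{B\in\cP_{q,i_1}},\qquad(\sigma(B))_{B\in\cP_{a,i_2}},\qquad(\sigma(B))_{B\in\cQ_{i_3},\,B\subseteq V_a}.
\]
Let $R_a=n/(q^4t_{a-1})\geq n^{1/2}$ be the number of $(a-1)$-cells in $V_a$. The first two vectors have dimension at most $q2^\ell/t_a=R_a/q^3$.

\begin{claim}
With high probability, each of these $27q$ forms satisfies $|F(\xi,\xi',\xi'')|\lesssim\sqrt{R_a}$ for all complex unit vectors $\xi,\xi',\xi''$.
\end{claim}

\begin{proof}
It suffices to consider real vectors. Fix unit vectors $\xi,\xi'$, and let $\xi_X,\xi'_Y\in\R^q$ be their restrictions to the parts of $X$ and $Y$. The vector $F(\xi,\xi')$ has $q$ coordinates for each $(a-1)$-cell $Z\subseteq V_a$. Each of them is a sum, over the relevant boxes $(X,Y,Z)$, of independent terms $\xi_X^T(\Pi-\E\Pi)\xi'_Y$, where $\Pi$ is a uniformly random $q\times q$ permutation matrix. Such a term has mean zero, absolute value at most $\|\xi_X\|_2\|\xi'_Y\|_2$, and variance at most $\|\xi_X\|_2^2\|\xi'_Y\|_2^2/(q-1)$. So each coordinate has variance at most $1/(q-1)$ and, by Hoeffding's inequality, subgaussian norm $O(1)$.

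The sum of the squares of the $q$ coordinates belonging to $Z$ therefore has mean at most $2$ and subexponential norm $O(q)$. These sums are independent for different $Z$. By Bernstein's inequality,
\[
\mathbb P\big(\|F(\xi,\xi')\|_2^2>3R_a\big)\le2\exp(-\Omega(R_a/q^2)).
\]
The two unit spheres have $1/4$-nets of size at most $9^{R_a/q^3}$, and the maximum of $\|F(\xi,\xi')\|_2$ is at most twice its maximum over these nets. Since $q$ is large, a union bound proves the claim.
\end{proof}

Fix permutations as in the claim. Put
\[
\eta_a^2=\sum_{i=1}^3\cE(\cP_{a,i}),\qquad\zeta_a^2=q\sum_{i=1}^3\ \sum_{B\in\cQ_i,\,B\subseteq V_a}|\sigma(B)|^2,\qquad\rho^2=\sum_{a=1}^q(\eta_a^2+\zeta_a^2),
\]
and let $M_a=(3nq^2t_a)^{1/2}$. The bound $|\sigma(B)|\le|B|$ gives $\eta_a\le M_a$ and $\zeta_a\le M_{a-1}$. Also $\sqrt{R_a}=\sqrt3\,n/(qM_{a-1})$, so the claim yields
\[
|\Phi|\lesssim\frac n{q^{3/2}}\,\eta_q\sum_{a=1}^q\frac{\eta_a\zeta_a}{M_{a-1}}\le\frac n{q^{3/2}}\,\eta_q\sum_{a=1}^q\min\Big\{M_a,\ \rho,\ \frac{\rho^2}{M_{a-1}}\Big\}.
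\]
The last sum is at most $5\rho$. Indeed, since $M_a\ge2M_{a-1}$, the terms with $M_a\le\rho$ contribute at most $2\rho$, so do the terms with $M_{a-1}>\rho$, and there is at most one other term. Therefore
\[
|\Phi|\lesssim\frac nq\Big(\eta_q^2+\frac{\rho^2}q\Big)=\frac nq\sum_{i=1}^3\Big(\cE(\cP_{q,i})+\frac1q\sum_{a=1}^q\cE(\cP_{a,i})+\cE(\cQ_i)\Big).
\]
The total weight of the partitions here is $9$. Together with \eqref{eq:split} and \eqref{eq:transversal}, this proves the lemma.
\end{proof}

\subsection{The additional edges}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Take $H_0$ and the weights $w_\cP$ from Lemma \ref{lem:H0}. We first define a weighted $k$-graph $H_1$. For each fine partition $\cP$ and each sequence $(u,v,w_1,\dots,w_{k-2})$ of distinct vertices with $u,v$ in the same part of $\cP$, add weight $36w_\cP n^{3-k}/q$ to the corresponding $k$-set. Every $k$-set receives weight $O(1/q)\le1$, transversal sets receive none, and the total weight is $O(n^2b)$.

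Fix a $3$-cut. We claim that the contribution of $\cP$ to its surplus in $H_1$ is at most
\begin{equation}\label{eq:H1}
\frac{w_\cP}q\big(-n\cE(\cP)+O(b|\sigma|^2+n^2)\big).
\end{equation}
Express the surplus in terms of $\psi$. We may include the $O(n^{k-1})$ sequences with a repeated vertex, as this causes an error of $O(w_\cP n^2/q)$. For $k=3$, the contribution is then $36w_\cP\Gamma(\cP)/q$, and \eqref{eq:H1} follows from \eqref{eq:Gamma}. For $k=4$, it is $36w_\cP/q$ times
\[
\Gamma(\cP)+\frac1n\sum_{B\in\cP}|B|\sum_{u\in B}\ \sum_{w,w'\in V}\psi(u,w,w')=\Gamma(\cP)-\frac49\sum_{B\in\cP}|B|\operatorname{Re}(\sigma(B)\bar\sigma)+O(b|\sigma|^2),
\]
and \eqref{eq:H1} follows from \eqref{eq:cross} and \eqref{eq:Gamma}.

Now sum \eqref{eq:H1} over $\cP$ and add the bound from Lemma \ref{lem:H0}. The terms $\cE(\cP)$ cancel, and since $b=o(n)$, the total coefficient of $|\sigma|^2$ is negative. Thus every $3$-cut of $H_0\cup H_1$ has surplus at most $O(n^2/q)$.

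Form $H$ by adding each $k$-set to $H_0$ independently, with probability equal to its weight in $H_1$. This creates no repeated edges. By Bernstein's inequality and a union bound over the $3^n$ cuts, with high probability we add $O(n^2b)$ edges, and the surplus of every cut is within $O(\sqrt{n\cdot n^2b})=o(n^2/q)$ of its expectation. Hence there is a $k$-graph with $m_\ell=\Theta(n^3/q)$ edges and $3$-surplus
\[
O(n^2/q)=O(m_\ell^{2/3}q^{-1/3})=O\big(m_\ell^{2/3}(\log\log m_\ell/\log m_\ell)^{1/3}\big).
\]

Finally, $m_{\ell+1}=O(m_\ell)$. Given $m$, repeatedly take the largest of these examples which fits into the remaining number of edges, and finish with $O(1)$ single edges. The remaining number decreases geometrically, and the surplus is additive over disjoint unions. So the disjoint union has $m$ edges and satisfies the required bound.
\end{proof}

\section{Concluding remarks}

\subsection*{The three regimes}
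The order of the smallest $r$-surplus depends only on the degree of the polynomial which gives the probability that an edge is cut. It is $m^{1/2}$ in degree two, $m^{2/3}(\log\log m/\log m)^{1/3}$ in degree three, and $m^{2/3}$ in all higher degrees. The pair $(3,4)$ is exceptional for the same reason as $(2,3)$: the size of a cut is determined by the underlying $(k-1)$-uniform multihypergraph.

\subsection*{Other constraints}
Our lower bounds use the definition of a cut only through Lemma \ref{lem:poly}. They therefore apply to any symmetric constraint on the colours of an edge for which some direction of bias gives a polynomial with no linear part, a negative quadratic coefficient, and degree at least three.

\end{document}
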